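\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\bH}{\mathbb H}
\newcommand{\p}{\mathfrak p}
\newcommand{\g}{\mathfrak g}
\newcommand{\gk}{\mathfrak k}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title{Endoscopy and a uniform bound for the cohomology of congruence ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the first Betti number of any congruence lattice in $PU(2,1)$ is at most an absolute constant times the $3/8$ power of its covolume. We also find the best constant in each commensurability class, up to a factor depending only on the degree of the field.
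\end{abstract}

\maketitle

\section{Introduction}

Let $\bH$ be the complex hyperbolic plane. An arithmetic lattice $\Gamma \subset PU(2,1)$ comes from a special unitary group attached to a CM extension $E/F$. The lattice is of the \emph{first type} if this group is defined by a Hermitian form in three variables, and of the \emph{second type} if it is defined by a division algebra. We call $\Gamma$ a \emph{congruence lattice} if it contains the image of a principal congruence subgroup of the special unitary group. It may have torsion, and it need not be cocompact. Write $V(\Gamma)$ for the volume of $\Gamma \backslash \bH$ and $b_1(\Gamma)$ for $\dim H^1(\Gamma,\C)$. Let $D_E$ and $D_F$ be the absolute values of the discriminants of $E$ and $F$.

For the principal congruence subgroups of a fixed cocompact lattice, Sarnak and Xue \cite{SX} proved $b_1 \ll_\epsilon V^{7/12+\epsilon}$ and conjectured the exponent $1/2+\epsilon$. Marshall \cite{M} proved $b_1 \ll V^{3/8}$ for the principal congruence subgroups of a fixed lattice, with level prime to a fixed finite set of places, and showed that $3/8$ cannot be lowered. This was extended to larger unitary groups, at levels divisible only by split primes, by Marshall and Shin \cite{MS} and by Dalal and Gerbelli-Gauthier \cite{DG}. In these results the constant depends on the lattice at the bottom of the tower. When the commensurability class varies, Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} proved that $b_1 = o(V)$ for torsion free congruence lattices, and that $b_1 \ll V/[F:\Q]$ in the cocompact case. We show that Marshall's exponent holds for all congruence lattices at once.

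\begin{theorem}
\label{main}
There are absolute constants $C, \delta > 0$ such that every congruence lattice $\Gamma \subset PU(2,1)$ satisfies
\[
b_1(\Gamma) \le C D_E^{-\delta}\, V(\Gamma)^{3/8}.
\]
\end{theorem}

For fields of bounded degree we determine how the constant depends on the field. Let $n = [F:\Q]$ and $d = D_E/D_F^2$, let $\eta$ be the quadratic character of $E/F$, and put
\[
c(E) = L(1,\eta)\, D_F^{-1} d^{-7/16}.
\]

\begin{theorem}
\label{sharp}
Every congruence lattice satisfies $b_1(\Gamma) \ll_n c(E) V(\Gamma)^{3/8}$. Every commensurability class of the first type contains congruence lattices of arbitrarily large covolume with $b_1(\Gamma) \gg_n c(E) V(\Gamma)^{3/8}$.
\end{theorem}

For example, the best constant for the Picard modular groups of an imaginary quadratic field of class number $h_E$ lies between two absolute multiples of $h_E D_E^{-15/16}$. Theorem \ref{main} implies that all smooth compact congruence quotients of $\bH$ have irregularity $O(c_2^{3/8})$ and second Betti number $c_2 + O(c_2^{3/8})$, where $c_2$ is the Euler number. The congruence hypothesis is necessary, since some arithmetic lattices surject onto nonabelian free groups and so have towers in which $b_1$ grows linearly; see \cite{St}. Congruence lattices of the second type have $b_1 = 0$ by a theorem of Rogawski \cite[Theorem 15.3.1]{R1}, and from now on we consider only the first type.

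As in \cite{M}, we start from Rogawski's description of $H^1$ by the endoscopic transfers of characters of $U(2) \times U(1)$. Marshall counts fixed vectors in these transfers by a fundamental lemma for principal congruence subgroups. We replace it by an inequality that holds for every compact open subgroup $K$ at every finite place (Proposition \ref{local}). The number of fixed vectors is bounded by the density at $0$ of the function $\det(1-g)$ on $K$. We split this density into a part that is bounded pointwise and a part that is bounded on $L^2$, following the idea of the Stein--Tomas restriction theorem \cite{T}. The doubling method expresses the second part through gamma factors, and estimating it comes down to counting the twists of a three dimensional Langlands parameter by conductor. The local constants obtained in this way have a convergent product. They are also small enough to be absorbed by Odlyzko's discriminant bounds when $n \to \infty$.

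\section{Notation}

\subsection{Number fields}

Let $\A$ and $\A_f$ be the adeles and finite adeles of $F$. For a finite place $v$ of $F$, let $q_v$ be the order of the residue field, $e_v \in \{1,2\}$ the ramification index in $E$, and $a_v$ the exponent of the discriminant of $E/F$, so that $d = \prod q_v^{a_v}$. Put $\kappa_v = 1$, $-1$ or $0$ according as $v$ is split, inert or ramified. On $E_v = E \otimes_F F_v$ we define $\|z\| = |z \bar z|_v^{1/2}$. If $E_v^-$ is the line of elements of trace zero, the values of $\| \cdot \|$ on $E_v^- \setminus \{0\}$ form the set $q_v^{a_v/2 + \Z}$.

Let $T = U(1)$ be the norm one torus of $E/F$. Let $T_v^c$ be the maximal compact subgroup of $T_v = T(F_v)$, and $T^c = \prod_{v \nmid \infty} T_v^c$. The group $T(F) \cap T^c$ consists of the roots of unity of $E$. Its order $w$ satisfies $w \ll n^2$. As $T$ has Tamagawa number $2$, the order of $T(F) \backslash T(\A_f)/T^c$ is
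\begin{equation}
\label{hT}
h_T = 2w (2\pi)^{-n} (D_F d)^{1/2} L(1,\eta) \prod_v e_v^{-1}.
\end{equation}

\subsection{Unitary groups and lattices}
\label{lattices}

Let $G$ be the unitary group of a Hermitian form on $E^3$ that has signature $(2,1)$ at one real place of $F$ and is definite at the others. We identify its center with $T$, and let $G^1$ be the kernel of $\det : G \to T$.

Let $\Gamma$ be a congruence lattice attached to $G$. It consists of $F$-points of the adjoint group \cite{Bo}, and since $3$ is odd these points form the group $G(F)/T(F)$. Let $\widetilde\Gamma$ be the preimage of $\Gamma$ in $G(F)$, and let $\Gamma^1 \subset \Gamma$ be the image of $\widetilde\Gamma \cap G^1(F)$. Then $\widetilde\Gamma \cap G^1(F) = G^1(F) \cap K$, where $K$ is the closure of this group in $G^1(\A_f)$, and $K$ is compact and open. The determinant embeds the finite group $\Gamma/\Gamma^1$ in $T(F)/T(F)^3$.

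\subsection{Measures}

Let $v$ be finite, and let $\psi_v$ be an unramified additive character of $F_v$. We give the Lie algebras of $G_v$ and $T_v$ the measures that are self-dual for $\psi_v(\tr XY)$ and $\psi_v(XY)$. These determine Haar measures on $G_v$ and $T_v$, and hence on $G^1_v = \ker (\det)$. We have
\[
\vol(T_v^c) = e_v (1 - \kappa_v/q_v) q_v^{-a_v/2}.
\]
By \cite{GG}, $q_v^{5a_v/2}$ times our measure on $G^1_v$ is the canonical measure that appears in Prasad's volume formula \cite{P}. For a compact open subgroup $K$ of $G^1_v$, or of a restricted product of these groups, we let $I(K)$ be the reciprocal of its canonical measure. Parahoric subgroups have canonical measure at most $1$ \cite[Proposition 2.10]{P}, so $I(K) \ge 1$. For $\Gamma^1$ and $K$ as in Section \ref{lattices}, Prasad's formula (see also \cite[Section 2]{PY}) gives
\begin{equation}
\label{volume}
V(\Gamma^1) \asymp (16 \pi^5)^{-n} D_F^4\, d^{5/2} I(K),
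\end{equation}
with absolute implied constants.

\section{The packets $\Pi(\xi)$}

Let $H = U(2) \times U(1)$. To define the transfer from $H$ to $G$, fix a unitary Hecke character $\mu$ of $E$ that extends $\eta$. We write a unitary character of $H$ as $\xi = (\alpha, \beta)$, where $\alpha$ is composed with the determinant of $U(2)$ and $\beta$ is a character of $U(1)$. The results of Rogawski that we use are summarized in \cite[Section 3]{M}.

\subsection{Local packets}

Let $v$ be finite, and let $\Pi_v(\xi)$ be the direct sum of the members of the packet attached to $\xi$. There is one member if $v$ is split, and there are two otherwise. The central character is $\alpha^2 \beta \mu_v$, and the character $\Theta_\xi$ of $\Pi_v(\xi)$ is the endoscopic transfer of $\xi$ \cite[Lemma 4.13.1 and Corollary 12.7.4]{R1}.

Let $g \in G_v$ be regular semisimple, with characteristic polynomial $P_g$. The stable classes in $H_v$ that match $g$ correspond to the roots $\lambda \in T_v$ of $P_g$. The transfer factor has absolute value $\|P_g'(\lambda)\|$, whose square is the ratio of the Weyl discriminants of $G_v$ and $H_v$. The Weyl integration formula \cite[Section 12.5]{R1} therefore gives
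\begin{equation}
\label{char}
\Theta_\xi(g) = \sum_{\lambda \in T_v,\ P_g(\lambda) = 0} \tau(g,\lambda)\, \frac{\alpha(\lambda^{-1} \det g)\, \beta(\lambda)}{\| P_g'(\lambda) \|},
\end{equation}
where $|\tau(g,\lambda)| = 1$ and $\tau$ does not depend on $\xi$. In particular, for fixed $\alpha$, the restriction of $\Pi_v(\alpha,\beta)$ to a compact subgroup depends only on the restriction of $\beta$ to $T_v^c$. We set
\[
\Omega_v = \bigoplus_{\beta} \Pi_v(\alpha,\beta),
\]
where $\beta$ runs over one unitary extension to $T_v$ of each character of $T^c_v$. Our estimates will not depend on $\alpha$.

\subsection{Global packets}

For all our lattices, including the noncocompact ones, $H^1$ is the space of square integrable harmonic $1$-forms \cite[Section 2.1]{DR}. Let $\cH$ be the direct limit of the groups $H^1(G(F) \backslash \bH \times G(\A_f)/\widetilde K, \C)$ over compact open $\widetilde K \subset G(\A_f)$. By \cite{R1,R2}, $\cH$ is a multiplicity free sum of constituents of the representations $\Pi_f(\xi) = \otimes_{v \nmid \infty} \Pi_v(\xi)$. Here $\xi$ is automorphic and $\xi_\infty$ lies in a set $\Xi_\infty$ of $2^n$ characters.

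For each $\xi_\infty = (\alpha_\infty, \beta_\infty) \in \Xi_\infty$, choose one automorphic $\alpha$ with infinite component $\alpha_\infty$, and define
\[
\cV = \bigoplus_{\xi_\infty \in \Xi_\infty} \bigoplus_\beta \Pi_f(\alpha,\beta),
\]
where $\beta$ runs over all automorphic characters with infinite component $\beta_\infty$. The group $T(F)$ acts trivially on $\cV$, so $\Gamma$ acts on it. We claim that
\begin{equation}
\label{b1V}
b_1(\Gamma) \le \dim \cV^\Gamma.
\end{equation}
Indeed, $G(F) \cap \widetilde K \subset G^1(F)$ when $\widetilde K$ is small. Restriction to the identity component is therefore a $G(F)$-equivariant surjection from $\cH$ to the direct limit $\cH^0$ of the first cohomology groups of the congruence subgroups of $G^1(F)$. If $\nu$ is a character of $T(F) \backslash T(\A_f)$, multiplying a class by $\nu \circ \det$ does not change its restriction, and replaces $(\alpha,\beta)$ by $(\alpha\nu,\beta\nu)$. So $\cH^0$ is a quotient of $\cV$. Every vector in $\cV$ has a finite $\Gamma$-orbit, and hence $\cV^\Gamma$ surjects onto $(\cH^0)^\Gamma = H^1(\Gamma,\C)$.

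\section{Fixed vectors at a finite place}

\begin{prop}
\label{local}
Let $v$ be a finite place, $K \subset G^1_v$ a compact open subgroup, and $\sigma$ a finite dimensional smooth representation of $K$. Then
\[
\dim (\Omega_v \otimes \sigma)^K \le e_v C_v\, I(K)^{3/8} \dim \sigma,
\]
where $C_v \ge 1$ depends only on $q_v$ and $e_v$. We have $C_v = 1 + O(q_v^{-5/3})$ with an absolute implied constant. Moreover $C_v \le 1 + 12/q_v$ if $e_v = 1$, and $C_v \le 2.2(1+12/q_v)$ if $e_v = 2$.
\end{prop}

The proof occupies this section. All objects in it are local, and we omit the subscript $v$. We write $I = I(K)$. The letter $c$ denotes a constant of absolute value $1$, not always the same one.

\subsection{Reduction to a density}

Let $U \subset T^c$ be an open subgroup. We take it small enough that it is torsion free, consists of squares of elements of $T^c$, and lies in the kernel of $\alpha^2\mu$. Then $J = KU \simeq K \times U$ is compact and open in $G$. Let $M$ be the contribution to $\dim(\Omega \otimes \sigma)^K$ of the characters $\beta$ that are trivial on $U$. It suffices to prove the stated bound for $M$.

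If $g \in J$, write $\det g = z^2$ with $z \in T^c$. Then $z^{-1} \det(1-g) \in E^-$, so $\|\det(1-g)\|$ is zero or lies in $q^{a/2+\Z}$. For $j \in \Z$, let $s_j$ be the proportion of $g \in J$ with
\[
\| \det(1-g) \| \le q^{-j-a/2}.
\]
Extend $\sigma$ to $J$ trivially on $U$. Summing \eqref{char} over $\beta$ and using $|\tr \sigma| \le \dim \sigma$, we find
\[
M \le \dim\sigma\, \frac{[T^c:U]}{\vol(J)} \int_J \sum_{\lambda \in U,\ P_g(\lambda) = 0} \|P_g'(\lambda)\|^{-1} dg.
\]
Near a simple root we have $\|P_g(z)\| = \|P_g'(\lambda)\| \|z - \lambda\|$, and the ball $\|z - \lambda\| \le r$ in $T$ has volume $r$ for small $r \in q^{a/2+\Z}$. For regular $g$ the integrand is therefore
\[
\lim_{j \to \infty} q^{j+a/2} \vol\{ z \in U : \|\det(1 - z^{-1} g)\| \le q^{-j-a/2} \}.
\]
As $J$ is invariant under $U$, Fatou's lemma gives
\begin{equation}
\label{density}
M \le e \dim \sigma \cdot (1-\kappa/q) \liminf_{j \to \infty} q^j s_j.
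\end{equation}

\subsection{The doubling kernel}

For a tempered irreducible representation $\pi$ of $G$, let $\omega_\pi$ be its central character and $\phi_\pi$ the three dimensional parameter of its standard base change to $GL_3(E)$. For a character $\nu$ of $T$ put $\nu_E(z) = \nu(z/\bar z)$, and let $\psi_E = \psi \circ \tr_{E/F}$. We use the following properties of the local Langlands correspondence (\cite[Section 13.2]{R1}, \cite[Theorem 2.5.1]{CZ}). The parameter $\phi_\pi$ is tempered, it is compatible with parabolic induction, and $\det \phi_\pi = (\omega_\pi)_E$. The parameter of $\pi \otimes \nu \circ \det$ is $\phi_\pi \otimes \nu_E$. The doubling gamma factor of $\pi$ is $\gamma(s,\phi_\pi,\psi_E)$. At a split place $\phi_\pi$ is the pair formed by a parameter of $GL_3(F)$ and its dual, and its gamma factor is the product of theirs.

Put $x = q^{-u}$, and define
\begin{equation}
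\label{gamma0}
\begin{split}
\gamma_0(u) &= \gamma(u,1,\psi)\gamma(u-1,\eta,\psi)\gamma(u-2,1,\psi) \\
&= c\, q^{3a/2} x^a \frac{(1-x)(1-\kappa q x)(1-q^2 x)}{(1-q^{-1}x^{-1})(1-\kappa q^{-2}x^{-1})(1-q^{-3}x^{-1})}.
\end{split}
\end{equation}

\begin{lemma}
\label{doubling}
For $\varphi \in C_c^\infty(G)$ and $\operatorname{Re} u \ge 3$, let $\cZ(u,\varphi) = \int_G \varphi(g) \|\det(1-g)\|^{u-3} dg$. Then $(1-x)(1-\kappa q x)(1-q^2x)\cZ(u,\varphi)$ is a Laurent polynomial in $x^{1/2}$. For almost all $u \in i\R$,
\[
\gamma_0(u) \cZ(u,\varphi) = c \int \omega_\pi(-1)\, \gamma\big( \tfrac{1+u}{2}, \phi_\pi, \psi_E \big) \tr \pi(\varphi)\, d\pi,
\]
where $d\pi$ is the Plancherel measure.
\end{lemma}

\begin{proof}
Consider the degenerate principal series of the doubled unitary group at $s = u/2$. We may regard $\varphi$ as a section supported on the open $G \times G$ orbit. The Cayley transform $g = (Y+1)(Y-1)^{-1}$ identifies the Siegel unipotent radical with the Lie algebra $\g$ of $G$. In these coordinates the restriction to $G$ of the intertwining integral of $\varphi$ is $k_u * \varphi$, up to an exponential factor in $u$, where $k_u(g) = \|\det(1-g)\|^{u-3}$.

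We need two facts, which are in \cite[Theorem 1.3 and Section 3]{KS} at nonsplit places and in \cite{GJ} at split places. First, this integral is rational in $x^{1/2}$ and becomes entire on division by $\zeta(u)L(u-1,\eta)\zeta(u-2)$. This is our first assertion. Second, the Fourier transform of the distribution $\|\det Y\|^{u-3}$ on $\g$ equals $c\,\gamma_0(u)^{-1}\|\det Y\|^{-u}$ on the set $\det Y \neq 0$.

Let $u \in i\R$, away from the poles. Then $k_u * \varphi$ is the restriction of a smooth section on the unitary axis. It is therefore bi-invariant under an open subgroup, and it is $O(\rho^{3/2})$ on the Cartan decomposition. Here $\rho = \|z\|^2$ at $\operatorname{diag}(z,1,\bar z^{-1})$, $\|z\| \le 1$, in the nonsplit case, and $\rho = \prod \min(|z_i|,|z_i|^{-1})$ at $\operatorname{diag}(z_1,z_2,z_3)$ in the split case. Harish-Chandra's $\Xi$-function is $\gg \rho$, so $k_u * \varphi$ lies in the Schwartz space. The functional equation of Lapid and Rallis \cite[Theorems 3 and 4]{LR} says that
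\[
\pi(k_u * \varphi) = N(u)\, \omega_\pi(-1) \gamma\big(\tfrac{1+u}{2},\phi_\pi,\psi_E\big)\, \pi(\varphi)
\]
for a meromorphic function $N(u)$ that does not depend on $\pi$. Plancherel inversion at the identity gives
\begin{equation}
\label{Nu}
\cZ(u,\varphi) = N(u) \int \omega_\pi(-1) \gamma\big(\tfrac{1+u}{2},\phi_\pi,\psi_E\big) \tr \pi(\varphi)\, d\pi.
\end{equation}

It remains to show that $N(u) = c\, \gamma_0(u)^{-1}$. We do this with a highly ramified twist, as in the proofs of stability of gamma factors (see \cite{Br}). Let $\gk \subset \g$ be a small lattice such that $\exp \gk$ is a group. Let $\nu$ be a unitary character of $T$ of very large conductor, and write $\nu(\exp z) = \psi(bz)$ for $z \in \tr \gk$, with $b \in E^-$. Take $\varphi = 1_{\exp \gk} \cdot \nu^{-1} \circ \det$. Since $\|b\|$ is large, $\|\det Y\|$ is constant on the translate of the dual lattice of $\gk$ by $b$. The second fact above gives
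\[
\cZ(u,\varphi) = \int_\gk \psi(-b \tr Y) \|\det Y\|^{u-3} dY = c\, \gamma_0(u)^{-1} \|b\|^{-3u}.
\]
The representations in \eqref{Nu} are the $\pi' \otimes \nu \circ \det$ with $(\pi')^{\exp \gk} \neq 0$. These $\pi'$ lie in finitely many Bernstein components, so their parameters have bounded ramification. By Deligne's theorem \cite[Lemme 4.16]{De},
\[
\gamma\big(\tfrac{1+u}{2},\phi_{\pi'} \otimes \nu_E,\psi_E\big) = \det \phi_{\pi'}(b)^{-1}\, \gamma\big(\tfrac{1+u}{2},\nu_E,\psi_E\big)^3 = c\, \omega_{\pi'}(-1) \|b\|^{-3u},
\]
with $c$ independent of $\pi'$. So the right side of \eqref{Nu} is $c N(u) \|b\|^{-3u} \varphi(1)$. As $\varphi(1) = 1$, the lemma follows.
\end{proof}

The analogous kernel for symplectic groups is studied in \cite{JLZ}.

\subsection{Gamma factors of twists}
\label{twists}

Let $X$ be the character group of $T^c$, with each point given mass $e^{-1}(1-\kappa/q)^{-1}$. Define the \emph{level} of $\nu \in X$ to be the conductor exponent of $\nu_E$ divided by $e$. It is an integer. The characters of level at most $m$ have total mass $q^m$ if $m \ge 1$, and $(1-\kappa/q)^{-1}$ if $m = 0$. At a split place, conductors and slopes always refer to the first component of $E = F \times F$.

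Fix a tempered $\pi$. Let $\rho_1,\rho_2,\rho_3$ be the irreducible constituents of the restriction of $\phi_\pi$ to the Weil group, each repeated as many times as its dimension. Put
\[
f_i(\nu) = \frac{1 + \operatorname{slope}(\rho_i \otimes \nu_E)}{e}, \qquad f(\nu) = f_1(\nu) + f_2(\nu) + f_3(\nu),
\]
where the slope is the Swan conductor divided by the dimension. The slope of an irreducible representation is the point at which the upper ramification groups begin to act trivially. Hence $f_i(\nu\nu') \le f_i(\nu)$ if the level of $\nu'$ is at most $f_i(\nu)$, and otherwise $f_i(\nu\nu')$ equals the level of $\nu'$. It follows that for each integer $m \ge 0$,
\begin{equation}
\label{ball}
\operatorname{mass} \{ \nu : f_i(\nu) < m+1 \} \le q^m,
\end{equation}
and that this set is empty if $m = 0$ and $e = 1$. Let $j(\nu)$ be the number of $i$ for which $\rho_i \otimes \nu_E$ is unramified. We call $\nu$ \emph{exceptional} if $j(\nu) > 0$.

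Define coefficients $c_k(\nu)$, $k \in \Z$, by expanding
\[
\omega_\pi(-1)\nu(-1)\, x^{-3a/2} \gamma\big(\tfrac{1+u}{2},\phi_\pi \otimes \nu_E,\psi_E\big)
\]
on $|x| = 1$ and taking the coefficient of $x^k$. Any half integral powers are discarded. At a split place we first average over the unitary extensions of $\nu$ to $T$. These coefficients have the following properties.

\begin{enumerate}
\item[(a)] $c_k(\nu) = 0$ for $k > f(\nu)$, and $|\sum_k c_k(\nu)| \le 1$.
\item[(b)] If $\nu$ is not exceptional, then $c_k(\nu) = 0$ for $k \neq f(\nu)$.
\item[(c)] $\sum_k |c_k(\nu)| \le \ell^{j(\nu)}$, where $\ell = 1$, $1+2/q$ or $1 + 2/\sqrt q$ according as the place is split, inert or ramified.
\end{enumerate}

To see this, let $\phi$ be a tempered three dimensional parameter over a field with residue field of order $q'$, and let $y = (q')^{-u/2}$. For an unramified additive character, the formulas for $L$- and $\epsilon$-factors give
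\begin{equation}
\label{blaschke}
\gamma\big(\tfrac{1+u}{2},\phi\big) = c\, y^{3 + \operatorname{Swan} \phi} \prod_r \frac{y^{-1} - r}{1 - \bar r y^{-1}}.
\end{equation}
There is one factor, with $|r| \le (q')^{-1/2}$, for each irreducible summand of $\phi$ on which inertia acts trivially. Each factor has absolute value $1$ on $|y| = 1$, and the absolute values of its coefficients sum to $1 + 2|r|$. This proves (a)--(c) at inert places, where $y = x$, and at ramified places, where $y = x^{1/2}$ and the conductor of $\psi_E$ contributes $x^{3a/2}$. At a split place, write \eqref{blaschke} as $\sum g_k y^k$. The dual parameter has gamma factor $\pm\sum \bar g_k y^k$. The average of the product over unramified twists is $\pm \sum |g_k|^2 x^k$, and $\sum |g_k|^2 = 1$ by Parseval's identity.

\subsection{A formula for the density}

Let $P(x) = \sum_j (s_j - s_{j+1}) q^{3j} x^j$. If $\varphi = 1_J/\vol(J)$, then $\cZ(u,\varphi) = q^{3a/2}x^{a/2} P(x)$. The measure $\tr \pi(\varphi)\, d\pi = \dim \pi^J d\pi$ is positive, and it is invariant under twisting by characters of $T$ that are trivial on $\det J = U^3$. Let $X_U \subset X$ be the set of restrictions of these characters. The total mass of the measure is
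\[
\vol(J)^{-1} = \vol(K)^{-1} \vol(U^3)^{-1} = q^{3a} I \operatorname{mass}(X_U).
\]
Let $\mathbf E$ denote the average over $\pi$ for the corresponding probability measure. Lemma \ref{doubling} and \eqref{gamma0} give
\begin{multline}
\label{PR}
(1-x)(1-\kappa qx)(1-q^2x) P(x) \\
= I (1-q^{-1}x^{-1})(1-\kappa q^{-2}x^{-1})(1-q^{-3}x^{-1}) R(x),
\end{multline}
where
\[
R(x) = \sum_k r_k x^k, \qquad r_k = c\, \mathbf E \int_{X_U} c_k(\nu)\, d\nu.
\]
The left side of \eqref{PR} is a Laurent polynomial in $x$, which is why half integral powers may be discarded. By (c) we have $\sum |r_k| < \infty$, so \eqref{PR} holds coefficient by coefficient.

Put
\[
t_j = q^j(s_j - \kappa q^{-2} s_{j-1}), \qquad \Delta_j = t_j - t_{j-1}.
\]
The coefficient of $x^j$ in $(1-\kappa qx)P(x)$ is $q^{2j}(t_j - t_{j+1}/q)$. So the coefficient $p_j$ of $x^j$ in $(1-\kappa qx)(1-q^2x)P(x)$ is $q^{2j}(\Delta_j - \Delta_{j+1}/q)$. The $p_j$ are bounded, by the first part of Lemma \ref{doubling}. As $s_j \to 0$, we have $\Delta_j = o(q^j)$, and hence $q^{2j}\Delta_j = \sum_{i \ge 0} q^{-3i} p_{j+i}$. By \eqref{PR}, $q^{2j} \Delta_j$ is therefore the coefficient of $x^j$ in $I\, S(x) R(x)$, where
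\[
S(x) = (1-q^{-1}x^{-1})(1-\kappa q^{-2}x^{-1})(1 + x + x^2 + \cdots).
\]
In particular $t_j$ has a limit $t_\infty$. Since $q^j s_j = \sum_{i \ge 0} (\kappa/q)^i t_{j-i}$, the inequality \eqref{density} becomes
\begin{equation}
\label{Mt}
M \le e\, t_\infty \dim \sigma.
\end{equation}

Summing $\Delta_j$ over $j \ge A$, for any integer $A$, we obtain
\begin{equation}
\label{split}
t_\infty = t_{A-1} + I q^{-2A} \sum_k r_k W(k-A),
\end{equation}
where $W(k)$ is the sum over $j \ge 0$ of $q^{-2j}$ times the coefficient of $x^j$ in $x^k S(x)$. Explicitly,
\[
W(k) = \frac{q^2 - \kappa}{q(q+1)} \quad (k \le 0), \qquad W(1) = W(0) - 1, \qquad W(k) = -\frac{(1-\kappa) q^{2-2k}}{q+1} \quad (k \ge 2).
\]
We shall use the consequences
\begin{equation}
\label{W}
\begin{gathered}
|W(k)| \le W(0) \le \min(1,\ 1 - q^{-1} + 2q^{-2}) \quad \text{for all } k, \\
|W(k)| \le \min(q^{-1},\ 2q^{1-2k}) \quad \text{for } k \ge 1.
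\end{gathered}
\end{equation}

\subsection{Counting twists}

Let $B = 3 + 4.5/q$ if $e = 1$ and $B = 7 + 11/q$ if $e = 2$, and put
\[
\theta = \max\big\{ 1 - q^{-1} + 3q^{-2},\ (B + 6.2 q^{-2})q^{-1/3},\ (B+3.8) q^{-2/3} \big\}.
\]

\begin{lemma}
\label{count}
For every tempered $\pi$ and every integer $A \ge 1$,
\[
\int_X \Big| \sum_k c_k(\nu) W(k-A) \Big|\, d\nu \le \theta q^{A/3}.
\]
\end{lemma}

\begin{proof}
Write $A = 3m + r$ with $m \ge 0$ and $r \in \{1,2,3\}$.

Suppose first that $r = 3$ and that some $\nu_0$ has $f_1(\nu_0) = f_2(\nu_0) = f_3(\nu_0) = m+1$. If $\nu/\nu_0$ has level at most $m+1$, then $f(\nu) \le A$, and the integrand is at most $W(0)$ by (a). If $\nu/\nu_0$ has level $m+1+h$ with $h \ge 1$, then $\nu$ is not exceptional and $f(\nu) = A + 3h$. By (b) and \eqref{W}, the integral is at most
\[
q^{m+1}\Big( W(0) + \sum_{h \ge 1} 2 q^{1-5h} \Big) \le (1 - q^{-1} + 3q^{-2}) q^{A/3}.
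\]

Now suppose that we are not in this case. We begin with the exceptional $\nu$. For each $i$, the set of $\nu$ for which $\rho_i \otimes \nu_E$ is unramified is either empty or a coset of the group of characters of level $0$. By (c), and because $\ell + \ell^2 \le \max(3\ell,\ell^3)$, the exceptional $\nu$ contribute at most
\[
B_0 = \frac{W(0)}{1-\kappa/q} \max(3\ell, \ell^3).
\]
At a split place $B_0 = 3$. At an inert place $B_0 = 40/9$ if $q = 2$, and $B_0 = 3 + 6q^{-1}(q+1)^{-2}$ otherwise. Thus $B_0 \le 3 + 3/q$ when $e = 1$. At a ramified place $B_0 \le 4 + 11/q$. For $q \ge 8$ this follows from $B_0 \le 3 + 6/\sqrt q$, and for $q = 2,3,4,5,7$ we have $B_0 \le 9.4$, $7.6$, $6.4$, $5.7$, $4.8$ respectively.

By \eqref{ball}, the nonexceptional $\nu$ with $\min_i f_i(\nu) < m+1$ contribute at most $3q^m$, and nothing if $m = 0$ and $e = 1$. In all cases these two contributions add up to at most $Bq^m$.

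Each remaining $\nu$ satisfies $m + h \le \min_i f_i(\nu) < m+h+1$ for some $h \ge 1$. For given $h$ they have mass at most $3q^{m+h}$, and $f(\nu) - A \ge 3h - r$. Also $f(\nu) > A$, because we have excluded the first case, and $\nu$ contributes only if $f(\nu)$ is an integer. If $r = 1$, their contribution is at most
\[
3q^m \sum_{h \ge 1} 2q^{3-5h} \le 6.2 q^{m-2}.
\]
If $r = 2$ or $3$, it is at most
\[
3q^m \Big( 1 + \sum_{h \ge 2} 2q^{7-5h} \Big) \le 3.8 q^m.
\]
As $q^m = q^{A/3} q^{-r/3}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Since $0 \le s_j \le 1$, we have $t_{A-1} \le (1+q^{-2})q^{A-1}$. As $I \ge 1$, we may choose $A \ge 1$ so that $z = I^{3/8} q^{-A}$ lies in $[q^{-1},1]$. Then \eqref{split} and Lemma \ref{count} give
\[
I^{-3/8} t_\infty \le \frac{1+q^{-2}}{qz} + \theta z^{5/3}.
\]
The right side is convex in $z$, so it is at most
\[
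C_v = \max\{ 1 + q^{-2} + \theta q^{-5/3},\ \theta + q^{-1} + q^{-3} \}.
\]
With \eqref{Mt}, this proves the inequality in the proposition.

For large $q$ we have $\theta = 1 - q^{-1} + 3q^{-2}$, so $C_v = 1 + O(q^{-5/3})$. For all $q$, the inequality of arithmetic and geometric means gives
\[
3q^{-1/3} \le 1 + \frac4q, \qquad 6.8q^{-2/3} \le 1 + \frac{6.9}q, \qquad 7q^{-1/3} \le 2 + \frac{12.8}q, \qquad 10.8 q^{-2/3} \le 2 + \frac{9.7}q.
\]
Using $q \ge 2$ in the other terms, we get $\theta \le 1 + 10.1/q$ if $e = 1$, and $\theta \le 2 + 24/q$ if $e = 2$. The explicit bounds for $C_v$ follow.
\end{proof}

The decomposition \eqref{split} loses nothing in the basic example. Let the place be split, let $K$ be the principal congruence subgroup of level $\p^k$, and take $A = 3k$. The two terms of \eqref{split} are then $q^{3k-1}(1-q^{-2})$ and $q^{3k}(1-q^{-1})$. Their sum $q^{3k}(1-q^{-3})$ is exactly $\dim \Omega^K$.

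\section{Proof of Theorems \ref{main} and \ref{sharp}}

\subsection{The upper bound}

Let $\Gamma$, $\Gamma^1$ and $K$ be as in Section \ref{lattices}. We first show that
\begin{equation}
\label{tensor}
\dim \big( \otimes_v \Omega_v \big)^K \le I(K)^{3/8} \prod_v e_v C_v.
\end{equation}
The group $K$ need not be a product. However, $K = K_S \times \prod_{v \notin S} K_v$ for some finite set $S$, and Proposition \ref{local} applies to each $K_v$. We treat $K_S$ by induction on $|S|$. Choose $v \in S$, and let $K'$ and $K''$ be the image and the kernel of the projection $K_S \to G^1_v$. Then $I(K_S) = I(K') I(K'')$. The space $\sigma$ of $K''$-fixed vectors in $\otimes_{v' \in S \setminus \{v\}} \Omega_{v'}$ is a smooth representation of $K'$, and the space of $K_S$-fixed vectors is $(\Omega_v \otimes \sigma)^{K'}$. Proposition \ref{local} completes the induction.

A character of $T^c$ is the restriction of at most $h_T$ automorphic characters $\beta$ with given $\beta_\infty$. So \eqref{tensor} and \eqref{hT} give
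\begin{equation}
\label{VK}
\dim \cV^K \le 2^n h_T\, I(K)^{3/8} \prod_v e_v C_v = 2w \pi^{-n} (D_F d)^{1/2} L(1,\eta)\, I(K)^{3/8} \prod_v C_v.
\end{equation}

We next pass from $\Gamma^1$ to $\Gamma$. The finite group $\Gamma/\Gamma^1$ acts on $\cV^{\Gamma^1} = \cV^K$. We claim that $\gamma \in \widetilde\Gamma$ has trace zero on this space unless $\det \gamma$ is a root of unity times an element of $T(F)^3$.

The trace of $\gamma$ on $\Pi_f(\alpha,\beta)^K$ is obtained by averaging the local characters \eqref{char} over elements of $\gamma K T^c$. The element $\gamma$ normalizes $K$, and $\gamma^3 \in \det(\gamma) K$. Hence every root $\lambda \in T_v$ that occurs satisfies $\lambda^3 \in \det(\gamma) T_v^c$. The trace therefore vanishes unless there is $z \in T(\A_f)$ with $z^3 \in \det(\gamma) T^c$. In that case every such $\lambda$ lies in $z_v T^c_v$, since $T_v/T_v^c$ is torsion free. Replacing $\beta$ by $\beta\chi$, where $\chi$ is a character of $T(F) \backslash T(\A_f)/T^c$, then multiplies the trace by $\chi(z)$. So the sum over $\beta$ vanishes unless $z \in T(F)T^c$, which proves the claim.

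It follows that at most three elements of $\Gamma/\Gamma^1$ have nonzero trace. By \eqref{b1V},
\[
b_1(\Gamma) \le \frac{3 \dim \cV^K}{[\Gamma:\Gamma^1]}.
\]
Now $V(\Gamma^1) = [\Gamma:\Gamma^1] V(\Gamma)$, and $\pi^{-1}(16\pi^5)^{3/8} < 7.71$. Combining this with \eqref{volume} and \eqref{VK}, we obtain
\begin{equation}
\label{upper}
b_1(\Gamma) \ll w\, 7.71^n\, c(E)\, V(\Gamma)^{3/8} \prod_v C_v,
\end{equation}
with an absolute implied constant. At most $n$ places have a given value of $q_v$, so $\prod_v C_v \ll_n 1$. This proves the upper bound in Theorem \ref{sharp}.

\subsection{Fields of large degree}

We now deduce Theorem \ref{main} from \eqref{upper}. Fix a small $\delta \in (0,1/100)$. Implied constants in this subsection depend only on $\delta$.

The function $(D_F d)^{s/2}\Gamma_\R(s+1)^n L(s,\eta)$ is entire, symmetric under $s \mapsto 1-s$, and has all its zeros in $0 < \operatorname{Re} s < 1$. By its Hadamard product it is increasing for $s \ge 1$. As $\Gamma_\R(2+\delta) \le \Gamma_\R(2)$, we get
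\[
L(1,\eta) \le (D_F d)^{\delta/2} L(1+\delta,\eta).
\]
Choose $Q = Q(\delta)$ so that $\prod_{q_v > Q} C_v (1-q_v^{-1-\delta})^{-1} \le \exp(\delta n)$ for every field $F$. For the other places we use
\[
C_v L_v(1+\delta,\eta) \le q_v^{2a_v/5}\, \frac{q_v+12}{q_v-1}.
\]
This follows from Proposition \ref{local}; at ramified places one uses that $q^{7/5}/(q-1) \ge 2.2$ for $q \ge 2$. Since $D_E = D_F^2 d$ and $2/5 + 3\delta/2 < 7/16$, the bound \eqref{upper} gives
\begin{equation}
\label{ratio}
\frac{D_E^\delta\, b_1(\Gamma)}{V(\Gamma)^{3/8}} \ll w\, (7.71 \exp \delta)^n D_F^{-1+3\delta} \prod_{q_v \le Q} \frac{q_v+12}{q_v-1}.
\end{equation}

We bound $D_F$ from below by the unconditional inequality of Odlyzko and Poitou, keeping the terms from the primes \cite[Section 2]{O}. Let $\varphi$ be a fixed even, smooth, compactly supported function with $\varphi \ge 0$, $\widehat\varphi \ge 0$ and $\varphi(0) = 1$. The explicit formula with test function $\varphi(y/Y)/\cosh(y/2)$ shows that, as $Y \to \infty$ and uniformly for totally real $F$,
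\[
\log D_F \ge (\log \Lambda - o(1))\, n + 4 \sum_v \sum_{k \ge 1} \frac{\log q_v}{q_v^k+1}\, \varphi\Big(\frac{k \log q_v}{Y}\Big) - O(Y).
\]
Here $\Lambda = 4\pi \exp(1 + \gamma_{\mathrm{Euler}}) > 60.8$. We have $(q+1)^{-1} + (q^2+1)^{-1} \ge q^{-1}$. Taking $Y$ large in terms of $\delta$, we conclude that
\[
D_F \gg \Big( 60.8^n \prod_{q_v \le Q} q_v^{4/q_v} \Big)^{1-\delta}.
\]
The right side of \eqref{ratio} is therefore
\begin{equation}
\label{final}
\ll w \Big( \frac{7.71 \exp \delta}{60.8^{1-4\delta}} \Big)^n \prod_{q_v \le Q} g_\delta(q_v), \qquad g_\delta(q) = \frac{q+12}{q-1}\, q^{-4(1-4\delta)/q}.
\end{equation}

We have $q \log \frac{q+12}{q-1} \le 13$ for $q \ge 2$, so $g_\delta(q) \le 1$ for all $q \ge 27$ when $\delta$ is small. Direct evaluation shows that $g_0(q) < 1$ for $9 \le q \le 25$, and gives the following upper bounds for the remaining prime powers.
\[
\begin{array}{c|cccccc}
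q & 2 & 3 & 4 & 5 & 7 & 8 \\ \hline
g_0(q) \le & 3.5 & 1.74 & 1.34 & 1.18 & 1.05 & 1.02
\end{array}
\]
There are at most $n$ places above each of $2$, $3$, $5$ and $7$, and $3.5 \cdot 1.74 \cdot 1.18 \cdot 1.05 < 7.6$. So for small $\delta$ the product in \eqref{final} is at most $7.6^n$. Finally, $7.71 \cdot 7.6 < 59 < 60.8$ and $w \ll n^2$. Hence \eqref{final} is bounded once $\delta$ is a sufficiently small absolute constant. This proves Theorem \ref{main}.

\subsection{The lower bound}

Here we use the description of $\cH$ by oscillator representations, due to Gelbart and Rogawski \cite{GR,R2}, in the form given in \cite[Proposition 4.13]{L}:
\[
\cH \simeq \bigoplus \omega(\mu,\varepsilon,\chi).
\]
In this sum $\mu$ runs over the Hecke characters of $E$ that extend $\eta$ and have weight one, so that $\mu$ determines a CM type. The datum $\varepsilon$ is a collection of classes $\varepsilon_v \in (E_v^- \setminus \{0\})/N E_v^\times$ at the finite places. It is required to be represented by a trace zero element of $E$ whose imaginary parts are negative on the CM type of $\mu$. The character $\chi$ of $T(F) \backslash T(\A_f)$ is arbitrary. The representation $\omega(\mu,\varepsilon,\chi)$ is the tensor product of the $\chi_v$-coinvariants of the oscillator representations $\omega(\mu_v,\varepsilon_v)$ of $G_v$. Changing $\mu_v$ twists $\omega(\mu_v,\varepsilon_v)$ by a character of the determinant.

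Any collection $\varepsilon$ that is a unit class almost everywhere is represented by an element of $E$, because we are free to choose the signs at the real places. Every CM type is the type of some $\mu$. So each such $\varepsilon$ occurs in the sum with some $\mu = \mu_\varepsilon$. Put $\cV' = \bigoplus_{\varepsilon,\chi} \omega(\mu_\varepsilon,\varepsilon,\chi)$.

We now choose $K = \prod K_v \subset G^1(\A_f)$. Let $M_v$ be the sum of $\dim \omega(\mu_v,\varepsilon_v,\chi_v)^{K_v}$ over $\varepsilon_v$ and over the possible restrictions of $\chi_v$ to $T_v^c$. It does not depend on $\mu_v$. Fix a split prime $\p \nmid 2$.

\begin{enumerate}
\item If $v \nmid 2\p$ is unramified in $E$, let $K_v$ be hyperspecial. The spherical vector shows that $M_v \ge 1$. The product of $I(K_v)$ over these places is $\ll_n 1$.

\item If $v \mid 2$, there are only finitely many possibilities for $E_v/F_v$ once $n$ is given. So we may choose $K_v$ with $M_v \ge 1$ and $I(K_v) \ll_n 1$.

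\item Let $v \nmid 2$ be ramified, with uniformizer $\varpi$ of $E_v$. Let $L$ be a self-dual Hermitian lattice, and let $K_v$ be the subgroup acting trivially on $L/\varpi^2 L$. Then $I(K_v) = q_v^8$. For each of the two classes $\varepsilon_v$, some multiple $L' = \varpi^k L$ is self-dual for the associated symplectic pairing. The vectors fixed by $\varpi L'$ in the Heisenberg group form a space of dimension $q_v^3$, on which the Heisenberg group of $\varpi^{-1}L'/\varpi L'$ acts irreducibly. The group $K_v$ commutes with this action, and so it acts by a character. This character is the ratio of two splittings of the metaplectic double cover over $K_v$, one coming from $G^1_v$ and one from the stabilizer of $L'$. It is trivial because $K_v$ is pro-$p$ with $p$ odd. Hence $M_v \ge 2q_v^3 = e_v I(K_v)^{3/8}$.

\item Let $K_\p$ be the principal congruence subgroup of level $\p^k$, with $k$ large. Then $I(K_\p) = q_\p^{8k}$. The local representations are induced from characters of a maximal parabolic subgroup. When $\chi_\p|_{T^c_\p}$ lies in a suitable coset of the group of characters modulo $\p^k$, the space of fixed vectors has dimension $|\mathbb P^2(\mathcal O_F/\p^k)| \ge q_\p^{2k}$.
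\end{enumerate}

For large $k$, the roots of unity of $E$ inject into $(\mathcal O_F/\p^k)^\times$. Whatever the choices at the other places, a proportion $1/w$ of the $q_\p^k(1-q_\p^{-1})$ characters in (4) then give a character of $T^c$ that is trivial on $T(F) \cap T^c$. Each of these extends to $T(F) \backslash T(\A_f)$ in $h_T$ ways. We have thus found a finite dimensional subspace $\cV'' \subset (\cV')^K$ with
\[
\dim \cV'' \gg_n \frac{h_T}{w}\, I(K)^{3/8} \prod_v e_v \gg_n (D_F d)^{1/2} L(1,\eta)\, I(K)^{3/8}.
\]

Choose a compact open subgroup $\widetilde K \subset G(\A_f)$ that fixes $\cV''$ and satisfies $\widetilde K \cap G^1(\A_f) = K$ and $T(F) \cap \det \widetilde K = 1$. For instance, multiply $K_v$ by a small central subgroup at a large finite set of places, and take hyperspecial subgroups elsewhere. The components of $G(F) \backslash \bH \times G(\A_f)/\widetilde K$ are indexed by $T(F) \backslash T(\A_f)/\det \widetilde K$. The twists of $\cV''$ by the characters of this group are linearly independent in $\cH^{\widetilde K}$, because a nontrivial twist preserves $\varepsilon$ and changes $\mu$. So some component has first Betti number at least $\dim \cV''$.

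This component is $\Gamma \backslash \bH$, where $\Gamma$ is the image of $G^1(F) \cap gKg^{-1}$ for some $g \in G(\A_f)$. As $I(gKg^{-1}) = I(K)$, formula \eqref{volume} gives $b_1(\Gamma) \gg_n c(E) V(\Gamma)^{3/8}$, and shows that $V(\Gamma) \to \infty$ as $k \to \infty$. This completes the proof of Theorem \ref{sharp}.

\end{document}
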